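\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\inv}{inv}
\def\GL{\mathrm{GL}}\def\ZZ{\mathbf Z}\def\QQ{\mathbf Q}\def\FF{\mathbf F}
\def\TT{\mathbf T}\def\DD{\mathbf D}\def\rE{\mathrm E}
\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cW{\mathcal W}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\fm{\mathfrak m}\def\fp{\mathfrak p}\def\fa{\mathfrak a}\def\fg{\mathfrak g}
\def\rbar{\overline r}\def\rhobar{\overline\rho}\def\std{\mathrm{std}}

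\title{Irreducibility in the mod $p$ cohomology of $U(3)$ arithmetic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the representation of $\GL_3(\QQ_p)$ on a Hecke eigenspace in the mod $p$ cohomology of a definite unitary group is irreducible and supersingular when the local Galois representation is irreducible and sufficiently generic. We work at minimal level and under the Taylor--Wiles hypotheses. It follows that the corresponding eigenspaces in completed cohomology are irreducible Banach representations, and that the classical ones are the completions of their locally algebraic vectors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main result}\label{sec:main}

The completed cohomology of a definite unitary group attaches to an automorphic Galois representation $r$ a unitary Banach representation $\Pi(r)$ of $\GL_n(\QQ_p)$, and to its reduction $\rbar$ a smooth mod $p$ representation $\pi(\rbar)$. These are the natural candidates for a $p$-adic and a mod $p$ local Langlands correspondence. A basic expectation, contained in the conjectures of \cite{BHHMS2}, is that at minimal level $\pi(\rbar)$ is irreducible and supersingular whenever $\rbar$ is irreducible locally at $p$. For $\GL_2$ over unramified extensions of $\QQ_p$ this is proved in generic cases in \cite{BHHMS2}, building on \cite{BP,BHHMS1,HW}.

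For $n=3$, Le \cite{Le} computed the lattices which $\Pi(r)$ induces on certain locally algebraic types when $\rbar$ is locally irreducible, and suggested that a structure theory for $\pi(\rbar)$ like the one for $\GL_2$ should exist. In generic tame cases one now knows the $\GL_3(\ZZ_p)$-socle of $\pi(\rbar)$ \cite{EGH,LLLM1}, the lattices in all tame types \cite{LLLM2}, and the invariants under the first congruence subgroup \cite{LLM}. These results describe finite-dimensional subspaces. That the last of these subspaces generates $\pi(\rbar)$ is recorded as an expectation in \cite{LLM}. We prove irreducibility in the locally irreducible case.

Let $F$ be a CM field in which $p$ splits completely, unramified at all finite places over its totally real subfield $F^+$. Let $\mathbf U/F^+$ be a unitary group in three variables which splits over $F$, is compact at infinity, and is quasisplit at all finite places. Let $\rbar:G_F\to\GL_3(\FF)$ be unramified outside $p$. We impose the Taylor--Wiles conditions: $\rbar(G_{F(\zeta_p)})$ is adequate, and $\zeta_p$ is not in the field cut out by $\operatorname{ad}\rbar$.

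Fix a place $v\mid p$ of $F^+$ and a place $\tilde v\mid v$ of $F$, and put $\rhobar=\rbar|_{G_{F_{\tilde v}}}$. We take infinite level at $v$ and hyperspecial level elsewhere. At each other place above $p$ we fix an algebraic weight $(x,y,z)$ with $x-z<p-3$. Let $\pi(\rbar)$ be the $\rbar$-eigenspace in the resulting space of mod $p$ automorphic forms (see \S\ref{sec:patch}).

We call an irreducible $\rhobar$ \emph{$\delta$-generic} if its restriction to inertia contains $\omega_3^{k_0+pk_1+p^2k_2}$, where $0\le k_i<p$ and the differences $k_i-k_j$ $(i\ne j)$ are at distance more than $\delta$ from $p\ZZ$.

\begin{thm}\label{main}
There is an absolute constant $\delta$ with the following property. If $\rhobar$ is absolutely irreducible and $\delta$-generic and $\pi(\rbar)\neq0$, then $\pi(\rbar)$ is an absolutely irreducible supersingular representation of $\GL_3(\QQ_p)$. In particular, it is generated by any one of its nine Serre weights.
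\end{thm}

\begin{corr}\label{banach}
In this situation, let $\Pi(r)$ be the eigenspace in completed cohomology of any $p$-adic Hecke eigensystem lifting that of $\rbar$. Then $\Pi(r)$ is a topologically irreducible Banach representation with reduction $\pi(\rbar)$. If $r$ is automorphic, then $\Pi(r)$ is the completion of its locally algebraic vectors.
\end{corr}

So the norm on locally algebraic vectors studied in \cite{Le} determines the whole of $\Pi(r)$. The constant $\delta$ comes from a compactness argument and we do not compute it. We do not prove that $\pi(\rbar)$ depends only on $\rhobar$.

\subsection{Methods and an overview of the paper}

As in \cite{BHHMS1,BHHMS2,HW}, we study the graded module of $\pi(\rbar)^\vee$ over the Iwasawa algebra of the pro-$p$ Iwahori subgroup, and we compare a multiplicity with self-duality. For $\GL_2$ the relations in the graded module are obtained from multiplicity-freeness, which fails for $\GL_3$ \cite{LLM}.

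We find the relations differently. In \S\ref{sec:iw} we glue eight Iwahori types into one lattice and study parahoric inductions of its quotients. In \S\ref{sec:gal} we use the monodromy condition of \cite{LLLM3} to construct four functions on the deformation ring, which act on the patched module of this lattice as the torus and a Casimir element do. We recall patching in \S\ref{sec:pat}. In \S\ref{sec:rel} we obtain two more relations by comparing orders of vanishing along a component of the special fibre. No deformation ring of higher weight has to be computed.

These relations bound a multiplicity by $12$, and in low degrees the nine Serre weights account for $9$. In \S\ref{sec:dual} we let the genericity tend to infinity and deduce that the socle is not isotropic for the duality pairing. Flatness of the patched module is obtained on the way, as in \cite{GN}. In \S\ref{sec:irr} we show that the subrepresentation generated by the socle has full dimension. For this we use the weight cycling of \cite{EGH} and the Hecke operator from Breuil's functor \cite{Br}. The theorem then follows from duality.

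\subsection{Notation}

Let $\FF$ be a sufficiently large finite field of characteristic $p$, and let $\cO=W(\FF)$. Put $G=\GL_3(\QQ_p)$ and $K=\GL_3(\ZZ_p)$, with principal congruence subgroups $K_m$. Let $I\subset K$ be the upper triangular Iwahori subgroup and $I_1$ its pro-$p$ radical. Let $N_0\subset K$ be the upper unipotent subgroup and $N_0'$ its centre. Let $\omega\in G$ generate the normalizer of $I$ modulo $I$, and let $w_0$ be the longest permutation matrix. Characters of $I$ over $\FF$, also called weights of $I$-representations, are triples of integers modulo $p-1$. Their Teichm\"uller lifts are written $\tilde\chi$.

\emph{Bounded} means bounded by an absolute constant. A character or Serre weight is \emph{generic} if its distance from the walls is at least $\delta$ minus a bounded amount. We always take $\delta$, and hence $p$, large compared with the bounded quantities that occur.

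Duals of smooth representations are right modules over Iwasawa algebras, and $\dim$ denotes their canonical (Gelfand--Kirillov) dimension. We turn left modules into right modules by $g\mapsto w_0\,{}^t\!g\,w_0$. With this convention we put
\[\rE^i(Z)=\Ext^i_{\FF[\![K]\!]}(Z,\FF[\![K]\!]),\qquad \DD Z=\operatorname{RHom}_{\FF[\![K]\!]}(Z,\FF[\![K]\!])[6].\]
These do not change when $K$ is replaced by an open subgroup. The functors $\rE^i$ preserve duals of admissible $G$-representations \cite{Ko}.

\section{Representations of the Iwahori subgroup}\label{sec:iw}

This section contains the representation theory that we need. It makes no use of Galois representations.

\subsection{The graded Iwasawa algebra}\label{sec:gr}

The Lie algebra of $I_1$ has the basis
\begin{gather*}
y_1=pE_{31},\quad y_2=E_{12},\quad y_3=E_{23},\\
z_1=E_{13},\quad z_2=pE_{21},\quad z_3=pE_{32},\qquad h_j=pE_{jj},
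\end{gather*}
with indices modulo $3$. The weight of $y_j$ is $\alpha_j=\varepsilon_{j-1}-\varepsilon_j$, and that of $z_j$ is $-\alpha_j$. Let $\fg$ be the reduction of this Lie algebra to $\FF$, with $y_j,z_j,h_j$ in degrees $1,2,3$. Up to antisymmetry, its only nonzero brackets are
\[[y_{j+1},y_{j-1}]=z_j,\qquad [y_j,z_j]=h_{j-1}-h_j.\]
Let $\cU$ be its enveloping algebra, and put $C=y_1z_1+z_2y_2+z_3y_3$. By \cite{La}, $\Lambda=\FF[\![I_1]\!]$ is filtered by ideals $\Lambda_k$ with $\gr\Lambda=\cU$, and the logarithm identifies $\Lambda/\Lambda_4$ with $\cU/\cU_{\ge4}$. Conjugation by $\omega$ permutes the indices cyclically.

The following standard facts hold for every complete filtered algebra whose graded algebra is $\cU$, over any field \cite{Bj}. Such an algebra is noetherian and Auslander regular. For a finitely generated module $Z\neq0$, the least $i$ with $\rE^i(Z)\ne0$ is $9-\dim Z$. Suppose $\dim Z\le3$. Pass to $\gr Z$, and then to the graded module for the Poincar\'e--Birkhoff--Witt filtration. Let $e(Z)$ be the length of the result at the prime $(h_1,h_2,h_3,y_1,z_2,z_3)$ of $\operatorname{Sym}\fg$. Then $e$ is additive, and $e(\rE^6(Z))=e(Z)$.

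\begin{lem}\label{count}
Let $j\in\{1,2,3\}$ and let $\nu$ be a scalar. Let $Z$ be a right $\cU$-module generated by an element killed by
\begin{equation}\label{rels}
h_1,\quad h_2,\quad h_3,\quad C,\quad y_{j+1}z_{j+1},\quad y_{j-1}y_{j+1}-\nu y_{j+1}y_{j-1}.
\end{equation}
Then $\dim Z\le3$ and $e(Z)\le1$. If $j=1$, then $e(Z)=0$.
\end{lem}
\begin{proof}
The last element is $(1-\nu)y_{j+1}y_{j-1}-z_j$. Multiplying it by $z_{j+1}$, which is central modulo the $h_i$, shows that $z_jz_{j+1}$ also kills the generator. So the commutative module attached to $Z$ is cyclic and is killed by the $h_i$, by
\[y_{j+1}z_{j+1},\qquad z_jz_{j+1},\qquad y_{j-1}z_{j-1}+y_jz_j,\]
and by $y_{j-1}y_{j+1}$ if $\nu\neq1$, or by $z_j$ if $\nu=1$. In both cases these equations define a variety of dimension $3$. After inverting $y_2,y_3,z_1$, they generate $(h_i,y_1,z_2,z_3)$ if $j\ne1$, and the unit ideal if $j=1$.
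\end{proof}

The next lemma is analogous to the main result of \cite{Ti}.

\begin{lem}\label{dimone}
A finitely generated $\FF[\![K_1]\!]$-module $Z$ on which the centre of $K_1$ acts trivially cannot have dimension $1$.
\end{lem}
\begin{proof}
Otherwise the graded module of $Z$ for the augmentation ideal is supported on finitely many lines in $\mathfrak{sl}_3^*$. The conjugates of $E_{13}$ span $\mathfrak{sl}_3(\FF_p)$. After conjugating by $K$, we may therefore assume that $E_{13}$ is nonzero on one of these lines.

Let $u=1+pE_{13}$. The microlocalization of $Z$ at $u-1$ is then a nonzero finite-dimensional vector space over $\FF(\!(u-1)\!)$. The elements $1+pE_{12}$ and $1+pE_{23}$ act linearly on it, and their commutator is the scalar $u^p$. Taking determinants gives a contradiction.
\end{proof}

\subsection{A lattice in eight types}\label{sec:eight}

Fix a generic character $\chi$. For $J\subset\{1,2,3\}$ let $\varepsilon_J=\sum_{i\in J}\varepsilon_i$, and let $\inv(J)$ be the number of pairs $i<j$ with $i\notin J$ and $j\in J$. Put
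\[V_J=\textstyle\bigwedge^{|J|}\cO^3\otimes\tilde\chi\tilde\varepsilon_J^{-1}.\]
This is a representation of $I$, and its basis vector $b_J$ indexed by $J$ has weight $\chi$. Let $Q\subset\bigoplus_JV_J$ be the $I$-lattice generated by $b=\sum_Jb_J$. Put $W=(Q/p)/\Lambda_4(Q/p)$, and let $W_3$ be the $\chi$-weight space of $\Lambda_3W$.

\begin{lem}\label{eight}
\begin{enumerate}
\item If $\operatorname{pr}_J$ is the projection to $V_J$, then $p\operatorname{pr}_J$ preserves $Q$.
\item The surjection $(\Lambda/\Lambda_4)\otimes\chi\to W$ is bijective in the weights $\chi$ and $\chi\pm\alpha_j$.
\item In $W$ we have $h_ib=\sum_{J\ni i}pb_J$ and $Cb=\sum_J\inv(J)\,pb_J$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $I_1$ is generated by the $\exp(y_j)$ and the scalar $1+p$, and $\exp(y_j)-1$ acts on $V_J$ as $y_j$. Each of the six orderings of $y_1y_2y_3$ sends $b$ to $\pm pb_J$, and $J$ runs through the subsets of size $1$ or $2$. Using also the scalar $1+p$, we find that the $\chi$-weight space of $Q$ is $\cO b+\sum_J\cO\,pb_J$. This gives (1).

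The six orderings and $h_1+h_2+h_3$ form a basis of the weight zero part of $\cU_3$. The vector $y_jb$ is primitive, and $y_{j+1}y_{j-1}b$ and $y_{j-1}y_{j+1}b$ are nonzero and lie in different $V_J$. Raising the degree of a word by $3$, without changing its weight, introduces a factor $p$ in each $V_J$. This gives (2). Part (3) is a direct computation.
\end{proof}

Thus a linear form $\xi$ on $W_3$ is the same as a linear form on the weight zero part of $\cU_3$. For $\xi\ne0$, let $W_\xi$ be the quotient of $W$ with socle $W_3/\ker\xi$. It contains $\chi$ twice, each $\chi\pm\alpha_j$ at most once, and no other weight. We write $\xi(h)=0$ if $\xi$ kills $h_1,h_2,h_3$. In that case the $z_j$ act centrally on $W_\xi$, and $z_j$ acts by zero if $\xi(y_jz_j)=0$.

\subsection{Induction to minimal parahoric subgroups}\label{sec:par}

Let $P_j$ be generated by $I$ and the affine simple reflection $s_j$ attached to $y_j$. It contains a copy $G_j$ of $\GL_2(\ZZ_p)$ whose root groups meet $I$ in $\exp(\ZZ_py_j)$ and $\exp(\ZZ_pz_j)$. Write $\Ind_j$ for $\Ind_I^{P_j}$.

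For generic $\chi$, the representation $\Ind_j\chi$ is nonsplit of length two. Denote its cosocle by $\sigma_j^+(\chi)$ and its socle by $\sigma_j^-(\chi)=\sigma_j^+(s_j\chi)$. Put $T_j=\sum_{c=0}^{p-1}\exp(cy_j)s_j$. An $I$-eigenvector $u$ of character $\chi$ defines a map out of $\Ind_j\chi$, and this map kills the socle if and only if $T_ju=0$.

\begin{lem}\label{minus}
Suppose $\xi(h)=0$ and $\xi(y_jz_j)=0$. On subquotients $V$ of $W_\xi$ there is an exact subfunctor $\Ind_j^-V\subset\Ind_jV$ which sends each character $\psi$ to $\sigma_j^-(\psi)$.
\end{lem}
\begin{proof}
Divide $P_j$ by the normal closure of the first congruence subgroups of $G_j$ and of the torus. The quotient is the group of $\FF_p$-points of $\mathbf P=(\GL_2\times\GL_1)\ltimes\mathbf G_a^4$. The image of $I$ is $\mathbf B(\FF_p)$ for a Borel subgroup $\mathbf B$.

The action on $W_\xi$ factors through $\mathbf B(\FF_p)$. It extends to $\mathbf B$, by the exponential on the unipotent part and by a choice of lift of $\chi$ on the torus. Choose the lift so that all the weights give line bundles on $\mathbf P/\mathbf B\cong\mathbb P^1$ of degree between $0$ and $p-1$. Algebraic induction is then exact on subquotients of $W_\xi$. Restriction to $\FF_p$-points embeds it in $\Ind_j$, and on a character the image is the socle.
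\end{proof}

\begin{lem}\label{edge}
Suppose $\xi(h)=0$ and $\xi(y_jz_j)\neq0$, and write $\sigma^\pm=\sigma_j^\pm(\chi)$. Then $\Ind_jW_\xi$ has a subrepresentation $Y$ whose image in the quotient $\Ind_j\chi$ is $\sigma^-$, and which surjects onto $\Ind_js_j\chi$ compatibly with the two maps to $\sigma^-$.
\end{lem}
\begin{proof}
Write $y=y_j$ and $z=z_j$. Let $W^0$ be the span of $b,yb,zb,yzb$. As a representation of $I\cap G_j$ it is $\std\otimes Z$, where $Z$ is two-dimensional, $yZ=0$ and $zZ\neq0$. We first work with $G_j$, and write $\Ind$ for induction from $I\cap G_j$. By the \emph{index} of a representation we mean the nilpotence index of $\exp(y)-1$.

The representation $\Ind Z$ has dimension $2p+2$, and its big cell shows that it has index $2p$. Its four constituents have dimension at least $3$. So its middle subquotient $E$, formed from the socle of the upper principal series and the cosocle of the lower one, is nonsplit. It has dimension $p-1$ and is the reduction of a cuspidal lattice, so it has index $p-1$. Hence the subquotient $\std\otimes E$ of $\Ind W^0$ has index $p$.

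This subquotient is an extension of $\sigma^-\oplus\kappa^-$ by $\sigma^+\oplus\kappa^+$, where $\dim\kappa^\pm=\dim\sigma^\pm-2$ and $\dim\sigma^++\dim\sigma^-=p+1$. If the component of the extension in $\Ext^1(\sigma^-,\sigma^+)$ vanished, the index would be at most $p-1$. Therefore $\Ind W^0$ has a $G_j$-subrepresentation $Y^0$ with cosocle $\sigma^-$ in which $\sigma^+$ occurs. The only copy of $\sigma^-$ in $\Ind(\rad W^0)$ is a subrepresentation. So $Y^0$ maps onto the socle of the quotient $\Ind\chi$.

Let $Y$ be the $P_j$-span of $Y^0$. Let $Y'\subset Y$ be the image of the augmentation ideal of the pro-$p$ radical of $P_j$. The part of $Y'$ on which the centre of $G_j$ acts as on $\sigma^+$ is spanned by the images of equivariant maps
\[\operatorname{End}(\std)\otimes Y^0\to\Ind(zW^0).\]
These come from the first congruence subgroup of $G_j$ and from the products of the two opposite unipotent blocks; longer products vanish on $W_\xi$.

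The weight $\sigma^+$ occurs once in $\Ind(zW^0)$, and it occurs as a quotient because $zW^0$ is a twist of $\std$. Any map $\operatorname{End}(\std)\otimes Y^0\to\sigma^+$ is zero, since $\sigma^-$ does not occur in $\operatorname{End}(\std)\otimes\sigma^+$. Thus $\sigma^+$ does not occur in $Y'$. So $Y/Y'$ is a representation of $\GL_2(\FF_p)$ with cosocle $\sigma^-$ in which $\sigma^+$ occurs. Such a representation surjects onto the nonsplit extension $\Ind_js_j\chi$.
\end{proof}

\subsection{Serre weights and principal series}\label{sec:wts}

Fix generic integers $a>b>c$ with $a-c<p$. Put $(n_0,n_1,n_2)=(a-1,b,c)$, with indices modulo $3$. Let $\cW$ consist of the nine Serre weights with the following highest weights modulo $p-1$:
\begin{gather*}
L_i:\ (n_i,n_{i+1},n_{i+2}+1),\qquad U_i:\ (n_{i+1},n_i+1,n_{i+2}),\\
S_i:\ (n_{i+2},n_{i+1},n_i+1).
\end{gather*}
The $L_i$ are in the lower alcove, and $S_i$ is the upper alcove reflection of $L_i$. Replacing $(a,b,c)$ by $(b+1,c,a-p)$ shifts $i$ by one.

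Call a character \emph{relevant} if it is obtained from a permutation of $(n_0,n_1,n_2)$ by adding $1$ to one entry. If that entry is $n_i$ and is in the $j$-th place, the character has \emph{type} $i$ and \emph{position} $j$. It is \emph{even} or \emph{odd} according to the sign of the permutation. Conjugation by $\omega$ preserves type and parity, and rotates the position.

For a Serre weight $\sigma$ of highest weight $\chi$ and $k\in\{2,3\}$, conjugate $\sigma_k^+(\chi)\subset\sigma$ by $\omega^{\pm1}$ to the other one of $P_2,P_3$, and induce to $K$. The result $\mathcal J_k(\sigma)$ is a parabolic induction with socle $\sigma$. The following is read off from \cite[Lemma 6.1.1]{EGH} and \cite[\S2.2]{Le}.

\begin{prop}\label{jh}
\begin{enumerate}
\item $\Ind_I^K\chi$ has a constituent in $\cW$ only if $\chi$ is relevant. If $\chi$ has type $i$, these constituents are $L_i,L_{i+1},U_i,S_i$, each occurring once.
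\item Let $\chi$ be odd, of type $i$ and position $j$. The constituents in $(1)$ which come from $\sigma_k^+(\chi)$ are: all four if $k=j$; $U_i$ and $L_i$ if $k=j+1$; $S_i$ and $L_i$ if $k=j-1$. $($For $k=1$, first conjugate by $\omega$.$)$
\item Apart from the socle, each of $\mathcal J_3(U_i)$ and $\mathcal J_2(S_i)$ has just one constituent in $\cW$, namely $L_i$. For the two $\mathcal J_k(L_{i+1})$ it is $U_i$ and $S_i$, respectively.
\end{enumerate}
\end{prop}

Let $\Nm=\sum_{n=0}^{p-1}\exp(nE_{13})$ in the group algebra of $K$.

\begin{lem}\label{norm}
The dual Weyl module $\overline V$, an extension of $L_i$ by $S_i$, embeds in $\mathcal J_2(S_i)$. The highest weight vector of $L_i$ lifts to $\overline V\cap\Nm\mathcal J_2(S_i)$.
\end{lem}
\begin{proof}
The embedding is restriction of algebraic sections to $\FF_p$-points. Take $i=0$, and put $r=p-1-b+c$, $s=p-1-a+b$ and $k=p-a+c$, so that $k<r,s$. Realize $\overline V$ as the forms of bidegree $(r,s)$ on the flag variety $\sum X_lX_l'=0$. The monomial
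\[f=X_1^{r-k}X_2^k(X_2')^k(X_3')^{s-k}\]
has weight $(a-1,b,c+1)$ and is fixed by $N_0'$. It is supported on the big cell, on whose image in the partial flag variety $N_0'/(N_0'\cap K_1)$ acts freely. So $f\in\Nm\mathcal J_2(S_0)$.

It remains to see that $f\notin S_0$. Let $\mathfrak n$ be the Lie algebra of $N_0$ over $\FF$, and let $u$ be the lowest weight vector of the Weyl module $\overline V^\vee$. The submodule $L_0^\vee$ has lowest weight vector $\theta u$, where $\theta\in U(\mathfrak n)$ has weight $k(\varepsilon_1-\varepsilon_3)$. In this weight and below, $U(\mathfrak n)$ acts freely on $u$. The form $f$ has kernel $E_{13}U(\mathfrak n)u$ in this weight.

Write $\theta=E_{13}^l\theta_0$ with $l$ maximal. If $l>0$, then $E_{21}\theta u$ is congruent to $lE_{13}^{l-1}E_{23}\theta_0u\neq0$ modulo $E_{13}^lU(\mathfrak n)u$. This is impossible for a lowest weight vector. Hence $l=0$, and $f$ pairs nontrivially with $L_0^\vee$.
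\end{proof}

\section{Galois deformation rings}\label{sec:gal}

Let $\rhobar$ be as in Theorem \ref{main}. Changing $\tilde v$ dualizes $\rhobar$ up to twist and composes $\pi(\rbar)$ with $g\mapsto{}^t\!g^{-1}$. We may therefore assume that the predicted weights of $\rhobar$ form a set $\cW$ as in \S\ref{sec:wts}; see \cite[\S6]{EGH}. The obvious weights are the $L_i$ and the $U_i$. The framed deformation ring $R^\square$ is formally smooth of relative dimension $18$ over $\cO$.

\subsection{Potentially crystalline quotients}\label{sec:kisin}

For a lattice $V$ such as $\tilde\chi$ or $V_J$, let $R(V)$ be the potentially crystalline quotient of $R^\square$ attached to the locally algebraic type $\Ind_I^KV$. We use the following results of \cite[\S5]{LLLM1} and \cite[\S\S3.5--3.6]{LLLM2}. The relevant characters correspond to the shapes of length two.

\begin{thm}\label{rings}
There are distinct primes $\fp_\sigma\ni p$ of $R^\square$, for $\sigma\in\cW$, such that $R^\square/\fp_\sigma$ is regular of dimension $12$. If $\chi$ is relevant of type $i$, then $R(\tilde\chi)$ is a power series ring over
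\[\cO[\![x,x',w,w']\!]/(xx'-p,\ ww'-p).\]
The minimal primes of its special fibre are the $\fp_\sigma$ with $\sigma\in\{L_i,L_{i+1},U_i,S_i\}$.
\end{thm}

Let $\fa_i\subset R^\square$ be the ideal of this special fibre.

The restriction of a lift to the Kummer tower is described by a Frobenius matrix $\Theta$ over Laurent series in $v$, up to $\Theta\mapsto X\Theta\varphi(X)^{-1}$, where $\varphi(v)=v^p$. This restriction is injective on first order deformations of $\rhobar$. For $\rhobar$ itself we may take $\overline\Theta=Dwv^\mu$, with $D$ constant diagonal, $w$ a $3$-cycle, and $\mu$ generic in the lower alcove. We lift $\overline\Theta$ to $\cO$. Let $\cI$ denote the power series matrices which are upper triangular modulo $v$.

We recall two facts from the theory of Kisin modules with tame descent data. For (K1) see \cite[\S\S4--5]{LLLM1} and \cite[\S3.4]{LLL}. For (K2) see \cite[\S\S5, 7.1]{LLLM3}.

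\begin{enumerate}
\item[(K1)] The obvious weights $\sigma$ correspond bijectively to the six permutations $\lambda$ of $(2,1,0)$. Over $R^\square/\fp_\sigma$ there is a Frobenius matrix in $\cI^\times v^\lambda\cI^\times v^{-\lambda}\overline\Theta$.
\item[(K2)] Let $\chi$ be relevant, let $R_J=R(V_J)$, and let $m_J$ be the sum of $(2,1,0)$ and the dominant permutation of $\varepsilon_J$. There are $\beta$ at bounded distance from $\mu$ and $s\in S_3$ with the following property. Over $R_J$ there is a Frobenius matrix $Bv^{\beta_J}$, where $\beta_J=\beta-s\varepsilon_J$, both $B$ and $(v+p)^3B^{-1}$ lie in $\cI$, and $\det B$ is a unit times $(v+p)^{3+|J|}$. The monodromy connection has a simple pole at $v=-p$ with exponents $-m_J$. Its polar part agrees with that of
\[N=-v\frac{dB}{dv}B^{-1}+B\,\frac{\beta_J}{p-1}\,B^{-1}\]
modulo $p^{\delta-c_0}R_J$, with $c_0$ bounded. All of this persists under base change by $\cI^\times$.
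\end{enumerate}

\subsection{Transversality and four functions}

\begin{lem}\label{rigid}
Over an $\FF$-algebra, suppose that $(\Theta_1\overline\Theta^{-1})^{\pm1}$ and $(\Theta_2\overline\Theta^{-1})^{\pm1}$ have poles of bounded order. If $X\Theta_1=\Theta_2\varphi(X)$, then $X\in\cI$. Moreover, $X\mapsto X-\overline\Theta\varphi(X)\overline\Theta^{-1}$ maps $\cI$ onto $\{Y\in\cI:\tr Y(0)=0\}$.
\end{lem}
\begin{proof}
Give $v^kE_{ij}$ the valuation $k+(\mu_i-\mu_j)/(p-1)$. The map $X\mapsto v^\mu\varphi(X)v^{-\mu}$ multiplies valuations by $p$. The equation therefore bounds $p-1$ times the valuation of $X$ below by an absolute constant. By genericity of $\mu$, this forces $X\in\cI$. For the second claim, $X\mapsto\overline\Theta\varphi(X)\overline\Theta^{-1}$ is topologically nilpotent on the radical of $\cI$, and is a $3$-cycle on the quotient.
\end{proof}

\begin{prop}\label{transverse}
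If $i\neq j$, some element of $\fa_j$ vanishes to order exactly one in $R^\square/\fp_{U_i}$.
\end{prop}
\begin{proof}
By (K1), a tangent vector to the component of an obvious weight has Frobenius matrix $(1+\epsilon Y)\overline\Theta$ with $Y\in\cI+v^\lambda\cI v^{-\lambda}$. By Lemma \ref{rigid}, $Y$ modulo $\cI$ depends only on the tangent vector. It vanishes only on the $9$-dimensional space of conjugations and unramified twists. For $\lambda$ and $w_0\lambda$ these classes lie in opposite nilpotent subalgebras. So the two $12$-dimensional tangent spaces span a space of dimension at least $15$.

The tangent space of $R^\square/\fa_j$ has dimension $14$ and contains those of $L_j,U_j,L_{j+1}$. Any four of the six permutations $\lambda$ include an opposite pair. So it cannot contain the tangent space of $U_i$.
\end{proof}

\begin{prop}\label{functions}
Let $\chi$ be relevant, and let $\fm$ be the maximal ideal of $R^\square$. There are $t_1,t_2,t_3\in\fm$ and $t_C\in(p,t_1,t_2,t_3)+\fm^2$ such that, for every $J$,
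\[t_i\equiv p\cdot\mathbf 1_{i\in J},\qquad t_C\equiv p\inv(J)\pmod{p\fm R_J}.\]
\end{prop}
\begin{proof}
By Lemma \ref{rigid} and successive approximation, the Frobenius matrix over $R_J$ can be put in the form $A\overline\Theta$. Here $A=A_0+A_1v^{-1}+\cdots$ is a polynomial in $v^{-1}$ of bounded degree, $A\equiv1$ modulo $\fm$, and $A_0$ is lower triangular with diagonal $(1,1,*)$.

Let $\mathcal A$ be the power series ring which classifies such a matrix $A$ together with a basis, up to scalars, of the associated representation. By Lemma \ref{rigid}, its tangent space injects into that of the framed deformations of the restriction of $\rhobar$ to the Kummer tower. So $\mathcal A$ is topologically generated by matrix entries of this representation. Hence the image of $\mathcal A$ in $\prod_JR_J$ lies in the image of $R^\square$, and it suffices to construct the functions in $\mathcal A$.

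Over $R_J$ we have
\[N=-v\frac{dA}{dv}A^{-1}+Aa_JA^{-1},\qquad a_J=w\Big(\frac{p\beta_J}{p-1}-\mu\Big).\]
The matrix $B$ is now a polynomial, and comparing degrees shows that $\det B$ is a constant times a power of $v+p$. So $N$ is a rational function whose only pole is at $-p$. Its value at infinity is $N_\infty=A_0a_JA_0^{-1}$. The coefficient of $(v+p)^{-1}$ is
\[\zeta=A_1A_0^{-1}+[A_1A_0^{-1},N_\infty].\]

Put $Z=\zeta+pN_\infty$. By (K2), the following hold modulo a large power of $p$: the matrix $\zeta$ has eigenvalues $pm_J$, and $Z=pN(0)$ is upper triangular with diagonal $p\beta_J/(p-1)$. Expanding $\tr\zeta^2=\tr(Z-pN_\infty)^2$ gives
\[Z_{ii}\equiv-p\beta_{J,i},\qquad \tr(ZN_\infty)\equiv\tfrac p2\big(\|\beta_J\|^2+\|\mu\|^2-\|m_J\|^2\big)\pmod{p^2}.\]
The last expression is $-p\inv(J)$ plus $p$ times an affine function of $\varepsilon_J$.

Replacing $a_J$ by $-w\mu$ defines $Z$ and $N_\infty$ over $\mathcal A$. This changes $Z$ and $\tr(ZN_\infty)$ only by elements of $p\fm R_J$. Take for the $t_i$ the diagonal entries of $Z$, reordered by $s$ and shifted by multiples of $p$. Take for $t_C$ the function $-\tr(ZN_\infty)$ plus a suitable linear combination of $p$ and the $t_i$. Since $N_\infty$ is diagonal modulo $\fm$, we have $t_C\in(p,t_1,t_2,t_3)+\fm^2$.
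\end{proof}

\section{Patching}\label{sec:pat}

\subsection{The patched module}\label{sec:patch}

Keep the setting of \S\ref{sec:main}. Let $V^v$ be the tensor product of the $\cO$-lattices in the algebraic representations fixed at the other places above $p$. Consider the automorphic forms on $\mathbf U$ of the given level with values in $V^v\otimes\cO[1/p]/\cO$, localized at $\rbar$. Let $H$ be the Pontryagin dual of this space, and let $\TT$ be the completed Hecke algebra acting on $H$. Then
\[\pi=\pi(\rbar)=(H/\fm_\TT H)^\vee,\qquad X=\pi^\vee.\]
The group $\mathbf U(F^+)$ has no element of order $p$, because $[F(\zeta_p):F]=p-1>3$. So no auxiliary level is needed.

Parts (1) and (2) below come from the construction in \cite{CEGGPS}. Part (3) is proved for minimal patching functors in \cite[\S3.5 and Theorem 5.1.1]{LLLM2}; note that $\Ind_I^K\chi$ has upper alcove cosocle when $\chi$ is odd.

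\begin{thm}\label{patch}
There are a power series ring $(R,\fm)$ over $R^\square$ and a finitely generated $R[\![K]\!]$-module $M$ with a compatible action of $G$, projective over $\cO[\![K]\!]$, with the following properties. For a representation $V$ of a compact open subgroup $K'$, write $M(V)=M\otimes_{\cO[\![K']\!]}V$.
\begin{enumerate}
\item There is a surjection $R\to\TT$. Compatibly with it, $H$ is the quotient of $M$ by a sequence of $\dim(R/p)-6$ elements of $\fm$ which is regular on $M/p$. In particular $M/\fm M=X$.
\item For $V$ as in \S\ref{sec:kisin}, the ring $R^\square$ acts on $M(V)$ through $R(V)$.
\item For a Serre weight $\sigma$, we have $M(\sigma)\cong R/\fp_\sigma$ if $\sigma\in\cW$, and $M(\sigma)=0$ otherwise. If $\chi$ is relevant and odd, then $M(\tilde\chi)\cong R\otimes_{R^\square}R(\tilde\chi)$.
\end{enumerate}
\end{thm}

The functor $M(\cdot)$ is exact and is unchanged by induction or conjugation. Moreover $\Hom_R(M(V),\FF)=\Hom_{K'}(V,\pi)$.

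\begin{corr}\label{nodes}
Let $\chi$ be odd, of type $i$ and position $j$.
\begin{enumerate}
\item The $\chi$-eigenspace of $\pi^{I_1}$ is a line, and it is killed by $T_1,T_2,T_3$. We have $M(\sigma_j^-(\chi))=0$, and $T_j$ is injective on the $s_j\chi$-eigenspace.
\item For $k=j\pm1$ there are $x_k,x_k'\in\fm$ with $q_k=x_kx_k'\in\fa_i$ and $M(\sigma_k^-(\chi))=x_kM(\chi)$. The module $M(s_k\chi)$ is cyclic, and its submodule $M(\sigma_k^+(\chi))$ is $x_k'M(s_k\chi)$.
\item $\fa_i\cap((p)+\fm^2)=(p,q_{j-1},q_{j+1})+\fm\fa_i$.
\end{enumerate}
\end{corr}
\begin{proof}
Part (1) follows from Proposition \ref{jh}(2), because $M(\chi)$ is cyclic and every $M(\sigma_k^+(\chi))$ is nonzero.

For $k=j\pm1$, the module $M(\sigma_k^+(\chi))$ is a Cohen--Macaulay quotient of $R/\fa_i$ with two components. These must meet in codimension one, so the quotient is cut out by one of the four variables in Theorem \ref{rings}. Call it $x_k$, and let $x_k'$ be its partner. The two quotients share exactly one component, so $q_{j-1}$ and $q_{j+1}$ are the two different products. This gives (3).

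Finally, $\Ind_ks_k\tilde\chi$ is the kernel of $\Ind_k\tilde\chi\to\sigma_k^+(\chi)$. Its patched module is the ideal $(p,x_k)=(x_k)$, which is free. This gives (2).
\end{proof}

\subsection{Duality}\label{sec:duality}

Repeat the construction with $\rbar^c$, the dual of $V^v$, and the place $\tilde v^c$. The local Galois representation is again $\rhobar$. We mark the resulting objects $H',M',\pi',X'$ with a prime. Everything proved about $M$ also holds for $M'$.

The Petersson pairing identifies $\Hom_{\cO[\![K]\!]}(H',\cO[\![K]\!])$ with $H$. This identification is $G$-equivariant, and taking adjoints identifies the two Hecke algebras. The following is a derived form of the self-duality in \cite{HW}.

\begin{prop}\label{dual}
There is an isomorphism $\DD(M'\otimes^L_{R'}\FF)\cong M\otimes^L_R\FF$ in the derived category of $\FF[\![K]\!]$-modules. If both derived fibres are concentrated in degree $0$, then $X$ and $X'$ are Cohen--Macaulay of dimension $3$, and there is a $G$-equivariant isomorphism $\rE^6(X')\cong X$.
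\end{prop}
\begin{proof}
Choose $n$ elements of $\TT$ which lift to generators of the maximal ideals of both $R/p$ and $R'/p$. Let $\cK$ and $\cK'$ be their Koszul complexes on $H/p$ and $H'/p$. By Theorem \ref{patch}(1),
\[\cK\simeq(M\otimes^L_R\FF)\otimes\textstyle\bigwedge^\bullet\FF^{n-6},\]
and likewise for $\cK'$. The dual of $\cK'$ is $\cK[-n]$. Perfect complexes over $\FF[\![K]\!]$ satisfy the Krull--Schmidt theorem, so we may cancel the exterior algebra. This proves the first claim, and Cohen--Macaulayness follows.

If the fibres are in degree $0$, the duality between $\cK'$ and $\cK$ gives $G$-equivariant isomorphisms $\rE^6(H_0\cK')\cong H_{n-6}\cK\cong X$.
\end{proof}

\section{Relations in the graded module}\label{sec:rel}

Filter $X$ by the submodules $X\Lambda_k$. The $\cU$-module $\gr X$ is generated by the dual of $\pi^{I_1}$. In this section we prove that the odd generators satisfy \eqref{rels}.

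\subsection{Orders of vanishing}

Let $V$ be a representation of $I$ of finite length. Suppose that its socle is an odd character of type $i$ and that it has no other constituent of type $i$. The localization of $M(V)$ at $\fp_{U_i}$ is then a line over the fraction field of $R/\fp_{U_i}$, and a generator of $M(\soc V)$ is a basis. For $f\in M(V)$, let $\val f$ be the $\fm$-adic order of its coordinate in this basis. Multiplication by an element of $\fm$ increases $\val$ by at least $1$.

\begin{lem}\label{val}
\begin{enumerate}
\item Let $V'\subset V$, and suppose $\val\ge0$ on $M(V')$. Let $f\in M(V)$ and $j\ne i$. If $\fa_jf\subset M(V')$, then $\val f\ge-1$. If $\fa_jf\subset\fm M(V')$, then $\val f\ge0$.
\item Let $E$ be a nonsplit extension of an odd character of type $j$ by a different odd character. Then $E$ embeds in $\pi$, and $\fa_jM(E)\subset\fm M(\soc E)$.
\end{enumerate}
\end{lem}
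\begin{proof}
Part (1) follows from Proposition \ref{transverse}.

For (2), conjugate by $\omega$ so that the socle has position $2$. It is then the highest weight of some $U_l$, the extension is along $y_3$, and $E$ is a subrepresentation of $U_l\subset\pi$. The resulting $R$-linear form on $M(E)$ kills $\fa_jM(E)$ and is nonzero on the cyclic module $M(\soc E)$.
\end{proof}

\subsection{The relations}

\begin{thm}\label{relations}
Let $\chi$ be odd of position $j$. The generator of $\gr X$ dual to $\chi$ is killed by the elements \eqref{rels}, for some $\nu\in\FF$.
\end{thm}
\begin{proof}
By symmetry we may assume that $\chi$ has type $0$ and position $2$. Let $u$ span the $\chi$-eigenspace of $\pi^{I_1}$. The other relevant characters at bounded distance from $\chi$ are
\[\chi'=\chi+\alpha_2\ \ (\text{type $1$, position $1$}),\qquad\chi''=\chi-\alpha_3\ \ (\text{type $2$, position $3$}).\]
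Take $W$ as in \S\ref{sec:eight}, and let $m\in M(W)$ lift a generator of $M(\chi)$. We identify $M(W_3)$ with $M(\chi)\otimes W_3$. Since $M(Q)\subset\bigoplus_JM(V_J)$, Lemma \ref{eight} and Proposition \ref{functions} give
\begin{equation}\label{central}
t_im\equiv m\otimes h_ib,\qquad t_Cm\equiv m\otimes Cb\pmod{\fm M(W_3)}.
\end{equation}
Taking $J=\emptyset$ in Proposition \ref{functions} also shows that $t_i,t_C\in\fa_0$.

\smallskip
\emph{Step 1: the elements $h_i$ and $C$.} Let $w\in\pi$ have weight $\chi$ and be killed by $\Lambda_4$. For $\theta\in\cU_3$ of weight zero, define $\xi(\theta)$ by $\theta w=\xi(\theta)u$. By Lemma \ref{eight}(2), $w$ defines an $R$-linear form $\phi:M(W)\to\FF$, whose restriction to $M(W_3)$ is given by $\xi$. Applying $\phi$ to \eqref{central} shows that $\xi(h)=0$ and $\xi(C)=0$.

\smallskip
\emph{Step 2: the element $y_3z_3$.} Keep $w,\phi,\xi$, and suppose that $\xi(y_3z_3)\neq0$. We first prove two claims.

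(a) \emph{We have $\val\ge0$ on $M(\rad W_\xi)$.} We have $\fa_2M(\Lambda_2W)\subset M(W_3)$. By Lemma \ref{val}(2),
\[\fa_1M(\rad W)\subset\fm M(\Lambda_2W)+M(W_3).\]
The form $\phi$ kills both left-hand sides, and an element of $M(W_3)$ killed by $\phi$ maps into $\fm M(\soc W_\xi)$. Now apply Lemma \ref{val}(1) twice.

(b) \emph{In $M(W_\xi)$ we have $q_3m\in\fm M(\rad W_\xi)$.} Modulo $M(W_3)$, write
\[q_3m=g'm'+g_1m_1+g_2m_2,\]
where $m',m_1,m_2$ are the top generators for the subrepresentations generated by $y_2b$, $y_1y_2b$, $y_2y_1b$. Consider the quotient of $W$ with socle spanned by $y_2b$. There $\val m\ge-1$ by Lemma \ref{val}(1). Since $q_3\in\fm^2$, we get $\val(q_3m)\ge1$, and so $g'\in\fm$.

Next consider the quotient with socle spanned by one of $y_1y_2b,\ y_2y_1b$, in which the other is zero. There $\val m'\ge0$ by Lemma \ref{val}, so again $\val m\ge-1$ and $\val(q_3m)\ge1$. Hence $g_1,g_2\in\fm$. The remaining term of $q_3m$ lies in $M(W_3)$ and is killed by $\phi$. This proves (b).

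Now take $Y\subset\Ind_3W_\xi$ from Lemma \ref{edge}, and let $f\in M(Y)$ lift a generator of $M(s_3\chi)$. After multiplying by a unit, $f=x_3m+f'$ with $f'\in M(\rad W_\xi)$. By (a) and (b), the element $x_3'f=q_3m+x_3'f'$ has valuation at least $1$.

On the other hand, by Corollary \ref{nodes}(2), $x_3'f$ maps to a generator of $M(\sigma_3^+(\chi))$. The weight $\sigma_3^+(\chi)$ occurs just once in $\Ind_3\rad W_\xi$, namely in $\Ind_3\soc W_\xi$. By Proposition \ref{jh}(2) it is the constituent which carries $U_0$. So $\val(x_3'f)=0$. This contradiction shows that $\xi(y_3z_3)=0$.

\smallskip
\emph{Step 3: the quadratic element.} It suffices to show that no vector $w'\in\pi$ of weight $\chi'$, killed by $\Lambda_3$, satisfies $y_3y_1w'=0$ and $y_1y_3w'=u$. Suppose that one does. Then $y_1w'$ is $I_1$-invariant of weight $\chi''$. Subtracting a vector given by Lemma \ref{val}(2), we may assume that $y_1w'=0$.

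Let $\xi$ now be the form which is $1$ on $y_1y_2y_3$, $y_1y_3y_2$, $y_2y_1y_3$, and $0$ on the other three orderings and on $h_1+h_2+h_3$. Then
\[\xi(h)=0,\qquad\xi(y_1z_1)=\xi(y_3z_3)=0,\qquad\xi(C)=-1.\]
The weight $\chi''$ does not occur in $W_\xi$. Let $V\subset W_\xi$ be generated by $y_2b$. It has basis $y_2b$, $y_3y_2b$, $y_1y_3y_2b$, and $M(V)=M(\rad W_\xi)$. It differs from the span of $w'$ only by irrelevant characters. So $w'$ defines an $R$-linear form $\phi$ on $M(V)$ which is nonzero on $M(\soc V)$.

By \eqref{central}, $\phi(t_im)=0$ and $\phi(t_Cm)\ne0$. Since $t_C\in(p,t_1,t_2,t_3)+\fm^2$, Corollary \ref{nodes}(3) shows that $\phi(q_km)\ne0$ for $k=1$ or $k=3$.

By Lemma \ref{minus}, $x_km\in M(\Ind_k^-W_\xi)+M(V)$. Multiplying by $x_k'$ gives
\[q_km\in M(\Ind_k^-V)+\fm M(V).\]
We obtain a contradiction by showing that $M(\Ind_k^-V)\subset\fm M(V)$. For $k=1$ we have $M(\sigma_1^-(\chi'))=0$, so $M(\Ind_1^-V)=x_1M(\soc V)$.

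For $k=3$, an element of $M(\Ind_3^-V)$ has the form $g'm'+g_0m_0$, where $g'\in\fm$ and $m_0$ generates $M(\soc V)$. This element vanishes at $\fp_{U_0}$, because $U_0$ is carried by $\sigma_3^+(\chi)$. The existence of $\phi$ gives $\fa_1m'\subset\fm m_0$, so $\val m'\ge0$. Hence $g_0\in\fm$, as required.
\end{proof}

\section{Duality and the socle}\label{sec:dual}

\subsection{Koszul complexes}\label{sec:kos}

Choose a regular system of parameters of $R/p$ such that, after omitting six of them $r_1,\dots,r_6$, the rest form a regular system of parameters of every $R/\fp_\sigma$. Let $P$ be the quotient of $M/p$ by the rest. They form a regular sequence on each $M(V)$ with $V$ of finite length over $\FF$. So $P$ is projective over $\FF[\![K]\!]$, and $M\otimes_R^L\FF$ is the Koszul complex of $r_1,\dots,r_6$ on $P$.

By Proposition \ref{jh}(1), $P$ is free of rank $72$ over $\Lambda$, with four generators for each relevant character. In particular, its size does not depend on $p$ or on the global data.

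\begin{lem}\label{koszul}
Let $\Lambda'$ be a complete filtered algebra with graded algebra $\cU$. Let $\cK$ be the Koszul complex of six commuting endomorphisms of a finite free $\Lambda'$-module. If $\dim H_0\cK\le3$, then $\cK$ is a resolution of $H_0\cK$, and $\DD\cK$ is a resolution of $\rE^6(H_0\cK)$.
\end{lem}
\begin{proof}
Apply the Artin--Rees lemma over the polynomial ring $\Lambda'[r_1,\dots,r_6]$. It shows that each $H_j\cK$ is a subquotient of an iterated extension of quotients of $H_0\cK$. Hence $\rE^i(H_j\cK)=0$ for $i<6$. Since $\cK$ has length $6$, the complex $\DD\cK$ resolves $\rE^6(H_0\cK)$. That module has dimension at most $3$, so dualizing again gives the first assertion.
\end{proof}

\subsection{The socle is not isotropic}

Let $Y$ and $Y'$ be the duals of the $K$-socles of $\pi$ and $\pi'$. Each is the sum of the duals of the nine weights in $\cW$.

\begin{thm}\label{noniso}
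If $\delta$ exceeds an absolute constant, then the following hold.
\begin{enumerate}
\item $M\otimes_R^L\FF$ and $M'\otimes^L_{R'}\FF$ are concentrated in degree $0$. In particular, $M$ is flat over $R$.
\item For every isomorphism $\iota:\DD(M'\otimes^L_{R'}\FF)\to M\otimes^L_R\FF$ over $\FF[\![K]\!]$, the induced morphism $\DD Y'\to Y$ is nonzero.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose not. Take a sequence of counterexamples with $\delta\to\infty$, each equipped with an isomorphism $\iota$ (Proposition \ref{dual}), and fix a nonprincipal ultrafilter. For a sequence of $\Lambda$-modules $Z$ with a uniformly bounded number of generators, let $Z^*$ be the inverse limit over $k$ of the ultraproducts of the $Z/Z\Lambda_k$. Then $\Lambda^*$ is a complete filtered algebra with graded algebra $\cU$, over the ultraproduct of the coefficient fields.

The Koszul complexes $\cK,\cK'$ of \S\ref{sec:kos} are given by $I$-equivariant matrices of fixed size. So are a homotopy equivalence representing $\iota$, its inverse, and the homotopies. We obtain Koszul complexes $\cK^*,\cK'^*$ over $\Lambda^*$ with $H_0\cK^*=X^*$, and a homotopy equivalence $\iota^*:\DD\cK'^*\to\cK^*$.

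A matrix entry linking an odd generator to an even one has generic weight, so it lies in $\Lambda_k$ with $k\to\infty$. Hence $\cK^*=\cK^*_{\rm odd}\oplus\cK^*_{\rm ev}$, and likewise for $\cK'^*$. The functor $\DD$ changes a character $\chi$ into $w_0\chi$, so $\iota^*$ exchanges the parities.

There are nine odd characters, three in each position. By Theorem \ref{relations} and Lemma \ref{count}, the modules $X^*_{\rm odd}$ and $X'^*_{\rm odd}$ have dimension at most $3$ and multiplicity at most $6$. By Lemma \ref{koszul}, the odd complexes and their duals are resolutions. Thus $\cK^*$ and $\cK'^*$ are resolutions, $X^*_{\rm ev}\cong\rE^6(X'^*_{\rm odd})$, and
\[\dim X^*\le3,\qquad\dim X'^*\le3,\qquad e(X^*)\le12.\]

The leading monomials of the relations of $\gr X^*$ are generated by finitely many of them. For almost all members of the sequence, these are also leading monomials of relations of $\gr X$. So $\dim X\le3$ for almost all members, and similarly for $X'$. By Lemma \ref{koszul}, assertion (1) holds for almost all members.

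A generic Serre weight agrees with a dual Verma module to a depth which tends to infinity with $\delta$. Hence $\gr Y^*$ is a sum of nine copies of $\cU/(h_i,y_1,z_2,z_3)\cU$, and the same holds for $Y'^*$. Both modules are therefore Cohen--Macaulay of dimension $3$ and multiplicity $9$. In
\[\rE^6(Y'^*)\to\rE^6(X'^*)\cong X^*\to Y^*,\]
the first map is injective and the last is surjective. The composite is nonzero, because $9+9>12$.

Regard this composite as a class in $\Tor_6^{\Lambda^*}(Y^*,Y'^*)$. Put $Y_k=Y/Y\Lambda_k$, and define $Y_k'$ in the same way. By linear compactness, the group is the inverse limit of the groups $\Tor_6^{\Lambda^*}(Y_k^*,Y_k'^*)$. So the class has nonzero image for some $k$.

Resolve each $Y_k$ by lifting the Chevalley--Eilenberg resolution of $\gr Y_k$. The ranks and the filtration shifts of these resolutions are bounded in terms of $k$. Their limit has exact graded complex, so it resolves $Y_k^*$. Tensoring with $Y'_k$ gives complexes of vector spaces of uniformly bounded dimension. Thus $\Tor_6^{\Lambda^*}(Y_k^*,Y_k'^*)$ is the ultraproduct of the groups $\Tor_6^\Lambda(Y_k,Y_k')$, compatibly with the classes defined by $\iota$. So $\DD Y_k'\to\DD Y'\to Y\to Y_k$ is nonzero for almost all members. This contradicts the choice of the sequence.
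\end{proof}

\section{Irreducibility of the eigenspace}\label{sec:irr}

\subsection{The subrepresentation generated by the socle}

For $\sigma\in\cW$, let $u_\sigma\in\pi$ be the highest weight vector of the unique copy of $\sigma$.

\begin{prop}\label{cycle}
Every nonzero subrepresentation of $\pi$ contains $\soc_K\pi$. Thus $\pi$ has a unique irreducible subrepresentation $\pi_0$. The two noncentral Hecke operators of each $\sigma\in\cW$ act by zero on $\Hom_K(\sigma,\pi)$.
\end{prop}
\begin{proof}
This is weight cycling, as in \cite{EGH}. The vector $\omega^{\pm1}u_\sigma$ defines a nonzero map $\mathcal J_k(\sigma)\to\pi$. Its restriction to the socle $\sigma$ is the Hecke operator. It sends the highest weight vector to the result of applying $T_2T_3$ or $T_3T_2$ to $\omega^{\pm1}u_\sigma$. One of these two operators is applied to an odd vector, so the result is zero by Corollary \ref{nodes}(1).

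The $G$-span of $\sigma$ therefore contains another constituent of $\mathcal J_k(\sigma)$ which lies in $\cW$. By Proposition \ref{jh}(3), $L_{i+1}$ leads to both $U_i$ and $S_i$, and each of these leads to $L_i$.
\end{proof}

Put $t=\operatorname{diag}(p,1,p^{-1})$. Define an operator on $\pi^{N_0'}$ by
\[\Phi(x)=\sum_{n\in N_0'/tN_0't^{-1}}ntx.\]
It satisfies $\Phi(nx)=tnt^{-1}\Phi(x)$ for $n\in N_0$.

\begin{lem}\label{phi}
We have $\Phi^m(u_{L_i})\ne0$ for all $i$ and all $m\ge0$.
\end{lem}
\begin{proof}
By induction on $m$, it suffices to show that $u_{L_i}\in\FF[N_0]\Phi(u_{L_{i+1}})$.

The vector $u=T_1u_{L_{i+1}}$ is nonzero by Corollary \ref{nodes}(1). Its character is odd, of type $i$ and position $1$. By multiplicity one, $u$ generates the image $E$ of $\mathcal J_2(S_i)$ in $\pi$. The map to $E$ kills $S_i$ but not $L_i$, so $u_{L_i}\in\Nm E$ by Lemma \ref{norm}.

By the Bruhat decomposition, $\Nm E=\sum_{w\in S_3}\FF[N_0]\Nm(wu)$. If $w$ has length at most one, then $N_0'$ fixes $wu$, and $\Nm(wu)=0$. If $w$ has length two, then $\Nm(wu)$ is a translate of $T_2u$ or $T_3u$, which vanish. Finally, $w_0s_1=t$ gives $\Nm(w_0u)=\Phi(u_{L_{i+1}})$.
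\end{proof}

\begin{prop}\label{large}
We have $\dim\pi_0^\vee\ge3$.
\end{prop}
\begin{proof}
Let $\chi$ be the highest weight of $L_0$. Let $\mathcal P$ be the smooth induction of $\chi$ to $I$ from the lower triangular matrices in $I$. Identify $\mathcal P$ with the locally constant functions on $N_0$. Let $\mathfrak b$ be the augmentation ideal of $\FF[\![N_0]\!]$. Its graded ring is the enveloping algebra of the Heisenberg Lie algebra, which is a domain of dimension $3$. Let $\mathcal P[k]\subset\mathcal P$ be the annihilator of $\mathfrak b^k$.

There is an $I$-equivariant embedding $L_0\to\mathcal P$ which sends $u_{L_0}$ to $1$, and its image contains $\mathcal P[3]$. Put $I^{(m)}=I\cap t^mIt^{-m}$. Translating by $t^m$ gives an embedding
\[\Ind_{I^{(m)}}^I(t^mL_0)\to\mathcal P.\]
Its image contains $\mathcal P[3p^m]$, because $t^m\mathfrak b^3t^{-m}\subset\mathfrak b^{3p^m}$. Frobenius reciprocity maps the same induced representation to $\pi_0$. We obtain an $N_0$-equivariant map $f:\mathcal P[3p^m]\to\pi_0$. The vectors of $\mathcal P[3p^m]$ are fixed by $N_0\cap K_{m+1}$, and hence by $K_{m+1}$. So the image of $f$ lies in $\pi_0^{K_{m+1}}$.

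The characteristic function of $t^mN_0t^{-m}N_0'$ lies in $\mathcal P[2p^m]$, and $f$ sends it to $\Phi^m(u_{L_0})\ne0$. So some linear form on $\pi_0$ pulls back to an element $\lambda\in\FF[\![N_0]\!]/\mathfrak b^{3p^m}$ which is not in $\mathfrak b^{2p^m}$. Since the graded ring is a domain, the translates of $\lambda$ span a space of dimension at least $\dim_\FF\FF[\![N_0]\!]/\mathfrak b^{p^m}$. Hence $\dim_\FF\pi_0^{K_{m+1}}$ is at least a constant times $p^{3m}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{noniso}(1) and Proposition \ref{dual}, the modules $X$ and $X'$ are Cohen--Macaulay of dimension $3$, and there is a $G$-equivariant isomorphism $\iota:\rE^6(X')\to X$. Let $X_0$ and $X_0'$ be the duals of $\pi_0$ and $\pi_0'$. They have dimension $3$ by Proposition \ref{large}.

The largest submodule of $X_0'$ of dimension less than $3$ is $G$-stable, so it is zero. Thus $X_0'$ is pure, and $\dim\rE^j(X_0')\le8-j$ for $j>6$ by \cite{Bj}. In particular $\rE^9(X_0')=0$. The centre of $K_1$ acts trivially on the irreducible representation $\pi_0'$. So Lemma \ref{dimone} shows that $\rE^7(X_0')$ and $\rE^8(X_0')$ are finite-dimensional. They are representations of $G$, so their constituents under $K$ are powers of the determinant.

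For $\sigma\in\cW$ and $j\le2$ we have $\Ext^j_K(\sigma,\det^k)=0$. Indeed, $H^\bullet(K_1,\FF)=\bigwedge^\bullet\mathfrak{gl}_3^*$, and the constituents of $\sigma\otimes\bigwedge^\bullet\mathfrak{gl}_3$ are generic. The constituents of the projective $\FF[\GL_3(\FF_p)]$-cover of a generic weight are also generic \cite[\S4.2]{LLLM2}. The vanishing follows from the Hochschild--Serre spectral sequence.

Consequently, restriction
\[\Hom(\DD X_0',Y)\to\Hom(\rE^6(X_0'),Y)\]
is injective. The nonzero morphism of Theorem \ref{noniso}(2) factors as $\DD Y'\to\DD X_0'\to X\to X_0\to Y$. Therefore the $G$-equivariant composite
\[\rE^6(X_0')\to\rE^6(X')\xrightarrow{\ \iota\ }X\to X_0\]
is nonzero. By Proposition \ref{cycle}, every proper $G$-stable submodule of $X$ maps to zero in $X_0$. Hence $\rE^6(X_0')\to\rE^6(X')$ is surjective.

Let $Z$ be the kernel of $X'\to X_0'$. Then $\rE^6(Z)$ embeds in $\rE^7(X_0')$, so $\dim Z<3$. A Cohen--Macaulay module is pure, so $Z=0$. Thus $\pi'$ is irreducible, and by symmetry so is $\pi$.

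The argument applies over every finite extension of $\FF$, so $\pi$ is absolutely irreducible. By the last assertion of Proposition \ref{cycle}, it is supersingular in the sense of \cite{He}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{banach}]
The eigensystem gives a homomorphism $R\to\TT\to\cO'$, where $\cO'$ is the ring of integers of a finite extension of $\cO[1/p]$. Since $M$ is flat over $R$, the module $M\otimes_R\cO'=H\otimes_\TT\cO'$ is torsion-free. It is therefore dual to the unit ball of $\Pi(r)$, and the reduction of this unit ball is $\pi(\rbar)$ with scalars extended.

The unit ball of a nonzero closed subrepresentation reduces to a nonzero subrepresentation, which is everything by Theorem \ref{main}. So $\Pi(r)$ is topologically irreducible. If $r$ is automorphic, the locally algebraic vectors form a nonzero $G$-stable subspace, which is therefore dense.
\end{proof}

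\begin{thebibliography}{BHHMS2}

\bibitem[BHHMS1]{BHHMS1} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).

\bibitem[BHHMS2]{BHHMS2} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, arXiv:2102.06188.

\bibitem[Bj]{Bj} J.-E.~Bj\"ork, \emph{The Auslander condition on Noetherian rings}, Lecture Notes in Math. 1404 (1989).

\bibitem[BP]{BP} C.~Breuil, V.~Pa\v sk\=unas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).

\bibitem[Br]{Br} C.~Breuil, \emph{Induction parabolique et $(\varphi,\Gamma)$-modules}, Algebra Number Theory 9 (2015).

\bibitem[CEG+]{CEGGPS} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v sk\=unas, S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).

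\bibitem[EGH]{EGH} M.~Emerton, T.~Gee, F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).

\bibitem[GN]{GN} T.~Gee, J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, arXiv:1609.06965.

\bibitem[He]{He} F.~Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).

\bibitem[HW]{HW} Y.~Hu, H.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Camb. J. Math. 10 (2022).

\bibitem[Ko]{Ko} J.~Kohlhaase, \emph{Smooth duality in natural characteristic}, Adv. Math. 317 (2017).

\bibitem[La]{La} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[Le]{Le} D.~Le, \emph{Lattices in the cohomology of $U(3)$ arithmetic manifolds}, arXiv:1507.04766.

\bibitem[LLL]{LLL} D.~Le, B.~V.~Le Hung, B.~Levin, \emph{Weight elimination in Serre-type conjectures}, Duke Math. J. 168 (2019).

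\bibitem[LLLM1]{LLLM1} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. 212 (2018).

\bibitem[LLLM2]{LLLM2} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Serre weights and Breuil's lattice conjecture in dimension three}, Forum Math. Pi 8 (2020).

\bibitem[LLLM3]{LLLM3} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[LLM]{LLM} D.~Le, B.~V.~Le Hung, S.~Morra, \emph{$K_1$-invariants in the mod $p$ cohomology of $U(3)$ arithmetic manifolds}, arXiv:2403.09843.

\bibitem[Ti]{Ti} J.~Timmins, \emph{The canonical dimension of modules for Iwasawa algebras}, arXiv:2306.09696.

\end{thebibliography}

\end{document}
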